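\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\trdeg}{\operatorname{tr.deg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

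\numberwithin{equation}{section}

\begin{document}

\title{Non-vanishing of almost all Welschinger invariants of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Welschinger invariant $W_{d,s}$ is a signed count of real rational plane curves of degree $d$ through $3d-1-2s$ real points and $s$ pairs of complex conjugate points. It is positive for $s=0$, but in general it can be negative or zero. We prove that, among the roughly $\frac34X^2$ invariants with $d\le X$, only $O(X\log^*X)$ vanish, where $\log^*$ is the iterated logarithm. Thus, for all pairs $(d,s)$ outside a set of density zero, every generic real configuration of the corresponding type lies on a real rational curve of degree $d$. The proof interpolates a solution of the open WDVV equations by $7$-adic analytic functions and shows, by an Ax--Schanuel argument, that none of these functions is identically zero.
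\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The number $N_d$ of rational curves of degree $d$ through $3d-1$ generic points of $\CC\PP^2$ is determined by Kontsevich's recursion~\cite{KM94}. Suppose that the configuration of points is {\it real}, that is, it consists of $r$ real points and $s$ pairs of complex conjugate points, where
\begin{gather}\label{eq:dimension}
r+2s=3d-1.
\end{gather}
The {\it real interpolation problem} asks whether at least one of the $N_d$ curves has to be real. Parity gives no information, because $N_d$ is even for $d\ge 3$.

\bigskip

J.-Y.~Welschinger~\cite{Wel05} counted each real curve with the sign $(-1)^e$, where $e$ is the number of its isolated real nodes, and proved that the result is an integer $W_{d,s}$ depending only on $d$ and~$s$. If $W_{d,s}\ne 0$, then a real curve exists for every generic configuration. Using G.~Mikhalkin's correspondence theorem~\cite{Mik05}, I.~Itenberg, V.~Kharlamov and E.~Shustin showed that $W_{d,0}\ge d!/2$, which solved the problem for configurations of real points~\cite{IKS03}. Positivity persists in the presence of a small number of conjugate pairs~\cite{IKS04,Shu06}.

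\bigskip

For arbitrary $s$ the situation is different. It was conjectured in~\cite{IKS04} that the numbers $W_{d,s}$ are non-negative and monotone in $s$, but both statements are false~\cite{Wel07,ABL11} (see also~\cite{Wel10}). For example,
$$
W_{3,4}=W_{4,5}=0,\qquad W_{7,10}=-14336.
$$
For $r\le 1$ Welschinger obtained a formula in which all terms have the same sign~\cite{Wel07}. In general the tropical formulas~\cite{Shu06,ABL11} have terms of both signs, and it is not known how much cancellation takes place. The non-vanishing results in the literature that we are aware of concern pairs $(d,s)$ in which one of the numbers $r,s$ is bounded. Such pairs have density zero.

\bigskip

In this paper we solve the real interpolation problem for a set of pairs $(d,s)$ of density one, with no restriction on the proportion of non-real points. Let $z(d)$ be the number of indices $0\le s\le\frac{3d-1}{2}$ with $W_{d,s}=0$. We prove in Theorem~\ref{theorem:main} that
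$$
\sum_{d\le X}z(d)=O(X\log^*X),
$$
where $\log^*X$ is the number of times that the logarithm has to be applied to $X$ in order to get a number not exceeding $1$. The total number of pairs with $d\le X$ is asymptotic to $\frac34X^2$. We also prove that, for every $\varepsilon>0$, the inequality $z(d)\le d^\varepsilon$ fails for only $O(\log^*X)$ degrees $d\le X$. We do not prove that the set of vanishing invariants is finite, and our method does not decide whether a given invariant vanishes.

\bigskip

We make no attempt to control signs. The generating series of the numbers $W_{d,s}$ satisfies the {\it open WDVV equations}, found by J.~Solomon~\cite{Sol07} (see also~\cite{HS12}) and proved by X.~Chen~\cite{Che22}. We rewrite them as a system of differential equations that is non-singular modulo~$7$. As a consequence, after splitting the pairs $(r,s)$ into finitely many residue classes, the invariants are approximated by $7$-adic analytic functions of $r$ and $s$, with an error that is exponentially small in $\min(r,s)$. Congruences of this kind for series in one variable go back to E.~Kummer and L.~Carlitz~\cite{Car41}; a decomposition close to the one we use appears in~\cite{Nis26}. Bounding the zeros of a sequence by those of a $p$-adic analytic function is Skolem's method, which was applied to Taylor coefficients of solutions of linear differential equations in~\cite{BBY12}.

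\bigskip

The main difficulty is to show that none of the interpolating functions vanishes identically. We prove that their values are the Taylor coefficients of a linear combination of finitely many solutions of the same non-linear system. One of these solutions is the enumerative one, and the initial values of the others are $7$-adic numbers about which we know very little. However, the restriction of each solution to a line is the inverse function of a solution of the symmetric square of a Lam\'e equation. An argument of J.~Ax~\cite{Ax71}, in the form developed in~\cite{BCFN21}, then shows that the other solutions cannot cancel the enumerative one.

\section{Welschinger invariants and the open WDVV equations}

This section recalls the equations satisfied by the numbers $N_d$ and $W_{d,s}$ and turns them into a first order system for seven functions of two variables.

\subsection{The closed and the open potentials}

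With $r$ given by~\eqref{eq:dimension}, put
$$
\Phi:=\sum_{d\ge 1}N_de^{dt_1}\frac{t_2^{3d-1}}{(3d-1)!},\qquad
F^o:=\sum_{\substack{d\ge 1\\ r,s\ge 0}}(-2)^{1-s}W_{d,s}\,e^{dt_1/2}\frac{x^r}{r!}\frac{t_2^s}{s!}.
$$
Subscripts $1,2,x$ on these series, and on the series $\lambda$ and $P$ below, denote derivatives with respect to $t_1,t_2,x$. We write
$$
A:=\Phi_{111},\quad B:=\Phi_{112},\quad C:=\Phi_{122},\quad D:=\Phi_{222},\qquad \lambda:=F^o_x.
$$
Kontsevich's recursion is the WDVV equation $D=B^2-AC$. Quantum multiplication by the classes of a line and of a point is described by the matrices
$$
L_1:=\begin{pmatrix}0&1&0\\ B&A&1\\ C&B&0\end{pmatrix},\qquad
L_2:=\begin{pmatrix}0&0&1\\ C&B&0\\ D&C&0\end{pmatrix},
$$
whose rows and columns are numbered by $0,1,2$. Consider the expressions
\begin{align*}
E_{11}&:=B+A\lambda_1+\lambda_2+F^o_{11}\lambda_x-\lambda_1^2,\\
E_{12}&:=C+B\lambda_1+F^o_{12}\lambda_x-\lambda_1\lambda_2,\\
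E_{22}&:=D+C\lambda_1+F^o_{22}\lambda_x-\lambda_2^2,\\
E&:=F^o_{22}+(A-\lambda_1)F^o_{12}+(\lambda_2-B)F^o_{11}.
\end{align*}
They are components of the associator of a product that extends the quantum product by one dimension. This way of reading the open WDVV equations is due to P.~Rossi, see~\cite[Section~2]{BB21}; such extensions are also studied in~\cite{Alc17}.

\begin{theorem}[\cite{Sol07,Che22}]\label{theorem:Solomon}
We have $E_{11}=0$ and $E=0$.
\end{theorem}

The two recursions for the plane are written out, with Welschinger's signs, in~\cite[Section~3]{CZ21}. Multiplied by $(-2)^{1-s}$, they express the vanishing of the coefficient of $x^{r-1}t_2^{s-1}$ in $E_{11}$ and of the coefficient of $x^rt_2^{s-2}$ in $E$, respectively. Apart from Theorem~\ref{theorem:Solomon}, the only facts about Welschinger invariants that we use are their integrality and the values $W_{1,0}=W_{2,0}=1$.

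A direct computation, using $D=B^2-AC$, gives the identities
$$
\frac{\p E_{11}}{\p t_2}-\frac{\p E_{12}}{\p t_1}=\frac{\p E}{\p x},\qquad
\lambda_xE=E_{22}+(A-\lambda_1)E_{12}+(\lambda_2-B)E_{11}.
$$
Every term of $E_{12}$ contains a positive power of $e^{t_1/2}$, so the first identity implies that $E_{12}=0$. The second one then implies that $E_{22}=0$.

\subsection{A linear system for the inverse function}

At the origin we have $\lambda=0$ and $\lambda_x=-2$. Hence there is a unique series $P\in\QQ[[u,t_1,t_2]]$ without constant term such that the equation $u=\lambda$ is equivalent to $x=P$. Let
$$
\xi=(\xi_0,\xi_1,\xi_2)^T:=(-P_u,P_1,P_2)^T=-\frac{1}{\lambda_x}(1,\lambda_1,\lambda_2)^T,
$$
and put $U:=3L_1-t_2L_2$ and $\Theta:=\operatorname{diag}\left(\frac32,\frac12,-\frac12\right)$.

\begin{lemma}\label{lemma:linear}
As a function of $u,t_1,t_2$, the vector $\xi$ satisfies
$$
\frac{\p\xi}{\p t_a}=-L_a\frac{\p\xi}{\p u}\quad(a=1,2),\qquad (U-u)\frac{\p\xi}{\p u}=\Theta\xi,\qquad P=2(u\xi_0-3\xi_1+t_2\xi_2).
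$$
\end{lemma}
\begin{proof}
The component $0$ of the first equation holds by the definition of $\xi$. For the other two, consider the Legendre transform $H:=F^o|_{x=P}-uP$. We have $\p_uH=-P$ and, for $a,b\in\{1,2\}$,
$$
\frac{\p^2H}{\p t_a\p t_b}=F^o_{ab}-\frac{\lambda_a\lambda_b}{\lambda_x}=(L_a\xi)_b,
$$
where the last equality is the equation $E_{ab}=0$. It remains to apply $-\p_u$.

By~\eqref{eq:dimension}, $3\lambda_1-t_2\lambda_2-\frac12x\lambda_x=\lambda$. Dividing by $\lambda_x$, we see that the operator $u\p_u+3\p_{t_1}-t_2\p_{t_2}$ multiplies $P$ by $-\frac12$, which is the third equation. Therefore, this operator sends $\xi$ to $-\Theta\xi$. Together with the first equation, this gives the second one.
\end{proof}

This linear system is B.~Dubrovin's system for the periods of the quantum cohomology of the plane~\cite{Dub99}.

\subsection{The non-linear system}

From now on we set $t_1=0$ and $t:=t_2$, and we consider
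$$
y=(y_1,\ldots,y_7):=(A,B,C,\lambda,\xi_0,\xi_1,\xi_2)
$$
as a tuple of series in $x$ and $t$. The relation $3\Phi_1=\Phi+t_2\Phi_2$ and Lemma~\ref{lemma:linear} give
\begin{gather}
A_x=B_x=C_x=0,\qquad 3A_t=2B+tB_t,\qquad 3B_t=3C+tC_t,\qquad 3C_t=4D+tD_t,\label{eq:system1}\\
\lambda_x=-\frac{1}{\xi_0},\qquad\lambda_t=\frac{\xi_2}{\xi_0},\qquad
\p_x\xi=\lambda_x(U-\lambda)^{-1}\Theta\xi,\qquad\p_t\xi=(\lambda_t-L_2)(U-\lambda)^{-1}\Theta\xi,\label{eq:system2}\\
x=2(\lambda\xi_0-3\xi_1+t\xi_2),\label{eq:system3}
\end{gather}
where $D$ stands for $B^2-AC$. The last three equations in~\eqref{eq:system1} are linear in $A_t,B_t,C_t$, with a determinant $\delta\in 27+t\,\ZZ[t,A,B,C]$. Thus, all first derivatives of $y$ are expressed as polynomials over $\ZZ[\frac12]$ in $t$, $y$ and the inverses of $\delta$, $\xi_0$ and $\det(U-\lambda)$.

\begin{definition}
A solution is a tuple $y$ of formal power series in $x,t$ over a field of characteristic zero such that $\xi_0$ and $\det(U-\lambda)$ have non-zero constant terms and equations \eqref{eq:system1}--\eqref{eq:system3} hold. The solution constructed above is called the enumerative solution.
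\end{definition}

A solution is determined by its constant term $y(0)$. For the enumerative solution,
\begin{gather}\label{eq:enumerative}
y(0)=\left(0,0,1,0,\tfrac12,0,0\right),\qquad\lambda=\sum_{m+2s=3d-2}(-2)^{1-s}W_{d,s}\frac{x^m}{m!}\frac{t^s}{s!}.
\end{gather}

The system is homogeneous: for $(n_1,\ldots,n_7):=(-2,-4,-6,-2,3,1,-1)$ and any $\mu\ne 0$, the substitution $y_i\mapsto\mu^{-n_i}y_i(\mu x,\mu^2t)$ sends solutions to solutions. Taking for $\mu$ a primitive cube root of unity $\omega$ and using uniqueness, we obtain the following statement.

\begin{lemma}\label{lemma:symmetric}
If the constant terms of $A,B,\lambda,\xi_1,\xi_2$ in a solution are zero, then $y_i(\omega x,\omega^2t)=\omega^{n_i}y_i(x,t)$ for all $i$.
\end{lemma}

\section{Lam\'e equations and algebraic independence}\label{section:Lame}

Here we restrict solutions over $\CC$ to the line $t=0$ and determine when the restrictions of different solutions can be algebraically related.

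\subsection{Restriction to $t=0$}

At $t=0$ the functions $A,B,C$ are constants, and the remaining components of a solution satisfy an analytic system of ordinary differential equations in $x$, so they converge. Let $\ell(x):=\lambda(x,0)$, let $P(u)$ be the inverse function of $\ell$, and put
$$
\Delta(u):=\det(u-3L_1)=u^3-3Au^2-18Bu-27C.
$$
Denote $\p_u$ by a prime. Equations~\eqref{eq:system2} and~\eqref{eq:system3} give $\xi_0=-P'$, $6\xi_1=-P-2uP'$ and $(3L_1-u)\xi'=\Theta\xi$. The last two rows of this system become
\begin{align*}
3\xi_2'&=\left(3B+Au-\tfrac13u^2\right)P''+\left(\tfrac32A-\tfrac23u\right)P'-\tfrac1{12}P,\\
\xi_2&=2u\xi_2'+6CP''+B(3P'+2uP'').
\end{align*}
Therefore,
\begin{gather}\label{eq:xi}
\xi_0=-P',\qquad\xi_1=-\tfrac16(P+2uP'),\qquad\xi_2=-\tfrac29\Delta P''+\left(3B+Au-\tfrac49u^2\right)P'-\tfrac1{18}uP,
\end{gather}
and, comparing the derivative of the last formula with the expression for $\xi_2'$, we get
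\begin{gather}\label{eq:third order}
2\Delta P'''+3\Delta'P''+\left(\Delta''+\tfrac12(u+3A)\right)P'+\tfrac14P=0.
\end{gather}

\begin{example}\label{example:hypergeometric}
For the enumerative solution we have $\Delta=u^3-27$, $P(0)=P''(0)=0$ and $P'(0)=-\frac12$. Equation~\eqref{eq:third order} says that $27P^{(n+3)}(0)=\left(n+\frac12\right)^3P^{(n)}(0)$, so
$$
P(u)=-\frac12\sum_{j\ge 0}\left(\frac12\cdot\frac32\cdots\frac{2j-1}{2}\right)^3\frac{u^{3j+1}}{(3j+1)!}.
$$
The inverse series is $-2\left(x+\frac{x^4}{4!}+8\frac{x^7}{7!}+240\frac{x^{10}}{10!}+\ldots\right)$, in agreement with the known values of~$W_{d,0}$.
\end{example}

\begin{definition}
A Lam\'e germ is a germ $\ell$ of a biholomorphic function at $x=0$, given together with constants $A,B,C$, such that $\Delta$ has simple roots, $\Delta(\ell(0))\ne 0$, and the inverse function of $\ell$ satisfies~\eqref{eq:third order}.
\end{definition}

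Consider the elliptic curve $w^2=\Delta(u)$ with the vector field $\p_z:=w\p_u$, and let $V:=\frac{1}{16}(u+3A)$. Equation~\eqref{eq:third order} takes the form
\begin{gather}\label{eq:symmetric square}
P_{zzz}+4VP_z+2V_zP=0.
\end{gather}
This is the symmetric square of the Lam\'e equation $\eta_{zz}+V\eta=0$. (For the enumerative solution, compare~\cite{Dub99,Mil19}.) We use standard facts of Picard--Vessiot theory, for which we refer to~\cite{PS03}.

\begin{lemma}\label{lemma:Galois}
The differential Galois group of the equation $\eta_{zz}+V\eta=0$ over the function field of the elliptic curve is $\SL_2$.
\end{lemma}
\begin{proof}
The only singular point is the point at infinity, where $V=\frac{1}{4z^2}+O(1)$. Both local exponents equal $\frac12$, so the local monodromy is a Jordan block with eigenvalue $-1$. It is a commutator in the monodromy group of the punctured torus. A proper algebraic subgroup of $\SL_2$ either consists of semisimple elements or lies in a Borel subgroup, and in the second case its commutators are unipotent. Hence the Galois group is not proper.
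\end{proof}

Let $G$ be a fundamental matrix with determinant $1$ of the system $G_z=TG$, where $T:=\left(\begin{smallmatrix}0&1\\-V&0\end{smallmatrix}\right)$. After the substitution $u=\ell(x)$, the function $w$ and the entries of $G$ become germs in $x$. Let
$$
\cF_\ell:=\CC(\ell,w,G)
$$
be the field they generate. It contains $x=P$ and all derivatives of $P$, and it is stable under $\p_x=P_z^{-1}\p_z$. By Lemma~\ref{lemma:Galois}, $G$ is a generic point of $\SL_2$ over $\CC(\ell,w)$. In particular, $\trdeg_{\CC(x)}\cF_\ell=3$.

\subsection{Relations between Lam\'e germs}

\begin{lemma}\label{lemma:dependent}
Suppose that Lam\'e germs $\ell$ and $\widetilde\ell$ are algebraically dependent over $\CC$. Then $\cF_{\widetilde\ell}=\cF_\ell$, and there is a constant $\kappa\ne 0$ such that
$$
\widetilde\ell+3\widetilde A=\kappa(\ell+3A),\qquad\widetilde\Delta(\widetilde\ell)=\kappa^3\Delta(\ell).
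$$
\end{lemma}
\begin{proof}
The field $\cK:=\CC(\ell,w,\widetilde\ell,\widetilde w)$ is a finite extension of $\CC(\ell,w)$. Since $\SL_2$ is connected, the operator in~\eqref{eq:symmetric square} remains irreducible over $\cK$. Hence it is the only monic operator of order $3$ in $\cK[\p_z]$ annihilating $x$. We have $\p_{\widetilde z}=h\p_z$ with $h\in\cK^*$, and the operator attached to $\widetilde\ell$, which also annihilates $x$, has the form $h^3\p_z^3+3h^2h_z\p_z^2+\ldots$. Thus $h$ is constant, and comparing the coefficients of $\p_z$ we get $\widetilde V=h^2V$. This is the first relation, with $\kappa=h^2$. Differentiating it, we obtain $\widetilde w=h\kappa w$, which gives the second one. The two Lam\'e equations now differ by a constant factor, so $\cF_{\widetilde\ell}=\cF_\ell$.
\end{proof}

The next statement is a special case of the Ax--Schanuel theorem of~\cite{BCFN21}. We include the proof, which follows~\cite{Ax71,BCFN21}.

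\begin{proposition}\label{proposition:Ax}
If Lam\'e germs $\ell_1,\ldots,\ell_n$ are pairwise algebraically independent over $\CC$, then the compositum $\cK:=\cF_{\ell_1}\cdots\cF_{\ell_n}$ has transcendence degree $3n$ over $\CC(x)$.
\end{proposition}
\begin{proof}
The upper bound is clear. Suppose that the $\cK$-vector space $\Omega^1$ of K\"ahler differentials of $\cK$ over $\CC$ has dimension at most $3n$. Consider the $\slt$-valued forms
$$
\theta_i:=G_i^{-1}dG_i-G_i^{-1}T_iG_i\,dz_i,\qquad dz_i:=\frac{d\ell_i}{w_i}.
$$
Their contractions with $\p_x$ vanish, and $d\theta_i+\theta_i\wedge\theta_i=0$. By Cartan's formula, their Lie derivatives along $\p_x$ vanish as well. The $3n$ components of $\theta:=(\theta_1,\ldots,\theta_n)$ lie in the hyperplane of $\Omega^1$ annihilated by $\p_x$, so they are linearly dependent over $\cK$.

Let $\vartheta_1,\ldots,\vartheta_k$ be a basis of the $\CC$-span of these components. It is linearly independent over~$\cK$. Indeed, applying the Lie derivative to a shortest relation with one coefficient equal to $1$, we would find that all its coefficients are constant. Hence $k<3n$. Write $\theta=\sum_ae_a\vartheta_a$ with $e_a\in\slt^n$, and let $\mathfrak h\subsetneq\slt^n$ be the span of the vectors $e_a$. Applying linear forms vanishing on $\mathfrak h$ to the equation
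$$
\sum_ae_a\,d\vartheta_a+\sum_{a<b}[e_a,e_b]\,\vartheta_a\wedge\vartheta_b=0,
$$
we see that $\mathfrak h$ is a Lie subalgebra. Since $G_i$ is a generic point of $\SL_2$ over $\CC(\ell_i,w_i)$, the three components of $\theta_i$ are linearly independent, so $\mathfrak h$ surjects onto each factor. By Goursat's lemma for simple Lie algebras, the projection of $\mathfrak h$ to some pair of factors $i\ne j$ is the graph of an automorphism of $\slt$. This automorphism is inner. After multiplying $G_j$ on the right by a constant matrix, we may therefore assume that $\theta_i=\theta_j$.

The matrix $Y:=G_jG_i^{-1}$ then satisfies $dY=T_jY\,dz_j-YT_i\,dz_i$. Consequently, its entries are algebraic over $\CC(\ell_i,\ell_j)$. As $\ell_i$ and $\ell_j$ are algebraically independent, $Y$ is an algebraic function of two independent variables with $\p_{z_j}Y=T_jY$. Giving a generic value to the first variable, we obtain an algebraic fundamental matrix of the $j$-th Lam\'e equation. This contradicts Lemma~\ref{lemma:Galois}.
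\end{proof}

\begin{corollary}\label{corollary:disjoint}
Let $\ell_0,\ell_1,\ldots,\ell_n$ be Lam\'e germs such that each $\ell_i$ with $i\ge 1$ is algebraically independent of $\ell_0$ over $\CC$. Then every element of $\cF_{\ell_0}\cap(\cF_{\ell_1}\cdots\cF_{\ell_n})$ is algebraic over $\CC(x)$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lemma:dependent}, we may discard some of the germs and assume that all of them are pairwise independent. A common element transcendental over $\CC(x)$ would give the bound $\trdeg_{\CC(x)}\cF_{\ell_0}\cdots\cF_{\ell_n}\le 3n+2$, contrary to Proposition~\ref{proposition:Ax}.
\end{proof}

\subsection{Derivatives in the transversal direction}

Suppose that the restriction $\ell$ of a solution is a Lam\'e germ. By~\eqref{eq:system1}, \eqref{eq:system2} and~\eqref{eq:xi}, the functions
$$
g_s(x):=(\p_t^s\lambda)(x,0)
$$
belong to $\cF_\ell$.

\begin{lemma}\label{lemma:transcendental}
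For the enumerative solution and every $s\ge 1$, the function $g_s$ is transcendental over $\CC(x)$.
\end{lemma}
\begin{proof}
Treat $t$ and the components of $y$ as independent variables, and let $\cR$ be the ring $\CC[t,y][\delta^{-1},\det(U-\lambda)^{-1}]$. Equations~\eqref{eq:system1} and~\eqref{eq:system2} express $\p_t$ as $\cD_0+\frac{\xi_2}{\xi_0}\cD_1$, where $\cD_0,\cD_1$ are derivations of $\cR$ with $\cD_0\lambda=0$, $\cD_1\lambda=1$ and $\cD_1\xi=(U-\lambda)^{-1}\Theta\xi$. By induction on $s$,
\begin{gather}\label{eq:pole}
\p_t^s\lambda\in\xi_0^{1-2s}\left((-1)^{s-1}(2s-3)!!\,\xi_2^s(\cD_1\xi_0)^{s-1}+\xi_0\cR\right),
\end{gather}
where $(-1)!!=1$. On the line $t=0$ we have $\xi_0=-P'$ and $\cD_1\xi_0=-P''$.

Equation~\eqref{eq:symmetric square} has the first integral $2PP_{zz}-P_z^2+4VP^2$. Evaluating it at $u=0$ for the enumerative solution, we get
$$
2x\Delta P''+x\Delta'P'-\Delta(P')^2+\tfrac14\ell x^2=\tfrac{27}{4}.
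$$
Thus $P''\in\CC(\ell,x,P')$. Orbits of non-zero vectors in the symmetric square of the standard representation of $\SL_2$ have dimension $2$, so the field $\CC(\ell,x,P',P'')$ has transcendence degree $2$ over $\CC(\ell)$. Hence $\ell,x,P'$ are algebraically independent.

As rational functions of these three variables, $P''$ and the components of $\xi$ are regular along the divisor $P'=0$, and on this divisor
$$
\Delta P''=\frac{27-\ell x^2}{8x}\ne 0,\qquad\xi_2=-\frac{27+\ell x^2}{36x}\ne 0.
$$
By~\eqref{eq:pole}, the function $g_s\in\CC(\ell,x,P')$ has a pole along $P'=0$. Therefore, it is not algebraic over $\CC(x)$.
\end{proof}

\section{$7$-adic interpolation of Hurwitz series}\label{section:interpolation}

In this section we prove Kummer type congruences for the coefficients of the enumerative solution and deduce an analytic interpolation from them. The valuation $v$ on $\overline{\QQ}_7$ is normalized by $v(7)=1$.

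\subsection{Kummer congruences}

For the ring of integers $\cO$ of a finite extension of $\QQ_7$, denote by $\cH_\cO$ the ring of {\it Hurwitz series}
$$
h=\sum_{m,s\ge 0}[h]_{m,s}\frac{x^m}{m!}\frac{t^s}{s!},\qquad[h]_{m,s}\in\cO.
$$
It is $7$-adically complete, and the derivations $\p_x,\p_t$ act on it by shifting the coefficients. A series whose constant term is a unit is invertible in $\cH_\cO$. If $h$ has no constant term, then $h^n/n!\in\cH_\cO$.

For the enumerative solution, the series $A,B,C,\lambda,\lambda_1,\lambda_2$ belong to $\cH_{\ZZ_7}$, and $\lambda_x$, $\delta$ and $\det(U-\lambda)$ are invertible there, because their constant terms are $-2$, $27$ and $27$. Hence
$$
S:=\ZZ_7\left[t,y,\delta^{-1},\xi_0^{-1},\det(U-\lambda)^{-1}\right]
$$
is a finitely generated subalgebra of $\cH_{\ZZ_7}$, stable under $\p_x$ and $\p_t$.

\begin{lemma}\label{lemma:Kummer}
There is a power $Q>1$ of $7$ such that, for $\p\in\{\p_x,\p_t\}$, $h\in S$ and $n\ge 1$,
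\begin{gather}\label{eq:Kummer}
\big(\p^{Q^2}-\p^Q\big)^nh\in 7^n\cH_{\ZZ_7}.
\end{gather}
\end{lemma}
\begin{proof}
Choose generators $h_1,\ldots,h_e$ of $S$ without constant terms, and let $J\subset S$ be the ideal generated by $7,h_1^7,\ldots,h_e^7$. Then $J\subset 7\cH_{\ZZ_7}$ and $\p J\subset J$. So $\p$ induces a derivation of the $\FF_7$-algebra $\operatorname{gr}S:=\bigoplus_{n\ge 0}J^n/J^{n+1}$, and all its powers $\p^{7^k}$ are also derivations of $\operatorname{gr}S$. This algebra is generated by the finite set $S/J\oplus J/J^2$. The sequence of maps induced by $\p^{7^k}$ on this set is eventually periodic in $k$, so for a suitable $Q=7^k$, common to $\p_x$ and $\p_t$, the derivations $\p^{Q^2}$ and $\p^Q$ agree on it. Then they agree on $\operatorname{gr}S$, which means that $\p^{Q^2}-\p^Q$ maps $J^n$ to $J^{n+1}$.
\end{proof}

We fix such a $Q$ and put $M:=Q(Q-1)$. Note that $M$ is divisible by $3$.

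\subsection{The ordinary part}

Let $\cO$ be obtained from the Witt vectors of $\FF_Q$ by adjoining a primitive $7$-th root of unity $\zeta_7$. Put $\pi:=\zeta_7-1$ and $\cH:=\cH_\cO$, and denote by $\widetilde\alpha$ the Teichm\"uller lift of $\alpha\in\FF_Q$. For $\chi=(\alpha,\beta)\in\FF_Q^2$ let
$$
\cH_\chi:=\left\{h\in\cH\ \middle|\ (\p_x-\widetilde\alpha)^nh\to 0\text{ and }(\p_t-\widetilde\beta)^nh\to 0\text{ as }n\to\infty\right\},
$$
where the limits are taken in the $7$-adic topology of $\cH$. The definition does not change if $\widetilde\alpha,\widetilde\beta$ are replaced by other lifts. So the Leibniz rule gives $\cH_\chi\cH_{\chi'}\subset\cH_{\chi+\chi'}$. Each $\cH_\chi$ is stable under $\p_x$ and $\p_t$, and $x,t\in\cH_0$.

We write $\cO\langle k,l\rangle$ for the ring of power series in $k,l$ with coefficients in $\cO$ tending to zero.

\begin{proposition}\label{proposition:interpolation}~\\
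1. The sum of the modules $\cH_\chi$ is direct and contains $S$. For $h\in S$ we write $h=\sum_\chi h_\chi$ and
$$
h^\ord:=\sum_{\chi=(\alpha,\beta),\ \alpha\beta\ne 0}h_\chi.
$$
2. For $h\in S$ and $m,s\ge 0$ we have $v\big([h]_{m,s}-[h^\ord]_{m,s}\big)\ge\lfloor\min(m,s)/Q\rfloor$.\\
3. For $h\in S$ and $m_0,s_0\ge 0$ there is a series $f\in\cO\langle k,l\rangle$ such that $[h^\ord]_{m_0+Mk,\,s_0+Ml}=f(k,l)$ for all integers $k,l\ge 0$.
\end{proposition}
\begin{proof}
In $\cO[Z]$ the polynomials $Z-\widetilde\alpha$ generate pairwise comaximal ideals, and
$$
Z^{Q^2}-Z^Q\equiv\prod_{\alpha\in\FF_Q}(Z-\widetilde\alpha)^Q\pmod 7.
$$
By~\eqref{eq:Kummer} and the Chinese remainder theorem, the class of $h\in S$ in $\cH/7^n\cH$ is a sum, over $\chi=(\alpha,\beta)$, of elements killed by powers of $\p_x-\widetilde\alpha$ and of $\p_t-\widetilde\beta$. Such a decomposition is unique, and each summand is obtained from $h$ by applying a polynomial in $\p_x,\p_t$. Passing to the limit in $n$, we get part~1. We also see that
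$$
\p^{nQ}(\p^M-1)^nh_\chi\in 7^n\cH,\qquad\p\in\{\p_x,\p_t\}.
$$

The operator $\p_x-\widetilde\alpha$ is locally nilpotent on the image of $\cH_\chi$ in $\cH/7^n\cH$. If $\alpha=0$, then $\p_x^M-1$ is injective on this image, so $\p_x^{nQ}h_\chi\in 7^n\cH$. If $\alpha\ne 0$, then $\p_x$ is injective on it, so $(\p_x^M-1)^nh_\chi\in 7^n\cH$. The same holds for $\p_t$ and $\beta$. The first alternative gives part~2. The second one shows that the numbers
$$
a_{ij}:=\left[(\p_x^M-1)^i(\p_t^M-1)^jh^\ord\right]_{m_0,s_0}
$$
satisfy $v(a_{ij})\ge\max(i,j)$. Since $v(i!j!)\le\frac{i+j}{6}$, the series $f:=\sum_{i,j}a_{ij}\binom ki\binom lj$ converges in $\cO\langle k,l\rangle$. By the binomial formula it has the values required in part~3.
\end{proof}

\subsection{The group of eigenvalues}

Let $\Gamma\subset\FF_Q^2$ be the subgroup generated by those $\chi$ for which $(y_i)_\chi\ne 0$ for some component $y_i$ of the enumerative solution. The next lemma is the only place where a special property of the prime $7$ is checked by computation.

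\begin{lemma}\label{lemma:ordinary}
The group $\Gamma$ contains an element $(\alpha,\beta)$ with $\alpha\beta\ne 0$.
\end{lemma}
\begin{proof}
A group is not a union of two proper subgroups. So it is enough to show that neither $\alpha$ nor $\beta$ vanishes identically on $\Gamma$. For this we check that $\p_x^n\lambda$ and $\p_t^nB$ do not tend to zero.

\bigskip

\noindent{\it The variable $x$}. Let $h=\sum_{n\ge 1}h_nx^n/n!$ with $h_n\in\ZZ_7$. By Legendre's formula, $6v(\pi^{n-1}/n!)+1$ is the sum of the digits of $n$ in base $7$. Hence the series $\pi^{-1}h(\pi Z)$ has integral coefficients, and its reduction modulo $\pi$ has the form $\sum_k\epsilon_kh_{7^k}Z^{7^k}$ with $\epsilon_k\ne 0$. This reduction is compatible with composition of series. For the series $P$ of Example~\ref{example:hypergeometric}, the coefficients $h_1$ and $h_7$ are units, and $h_{7^k}$ is divisible by $7$ for $k\ge 2$. So the reduction of $P$ is a polynomial of degree $7$, and its compositional inverse cannot be a polynomial. Therefore, $[\lambda]_{7^k,0}$ is a unit for infinitely many~$k$.

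\bigskip

\noindent{\it The variable $t$}. We work in the ring $\cH_{\ZZ_7}/7\cH_{\ZZ_7}$. For $k\ge 1$ the operator $\p_t^{7^k}$ is a derivation of this ring that kills $t$ and commutes with $\p_t$. Applying it to~\eqref{eq:system1}, solved for $A_t,B_t,C_t$, we see that all the vectors $\p_t^{7^k}(A,B,C)$ satisfy the same linear system of first order. A solution of such a system in Hurwitz series is determined by its constant term. The constant term of $\p_t^{7^k}(A,B,C)$ is $(0,d^2N_d,0)$, where $3d-2=7^k$. For $k=1,2$ we have $d=3,17$. Kontsevich's recursion
$$
N_d=\sum_{a+b=d}N_aN_b\left(a^2b^2\binom{3d-4}{3a-2}-a^3b\binom{3d-4}{3a-1}\right),\qquad N_1=1,
$$
gives the following residues:
$$
\begin{array}{c|ccccccccccccccccc}
d&1&2&3&4&5&6&7&8&9&10&11&12&13&14&15&16&17\\\hline
N_d\bmod 7&1&1&5&4&0&4&0&2&5&6&6&0&3&0&5&3&2
\end{array}
$$
Thus $\p_t^{49}(A,B,C)\equiv-\p_t^7(A,B,C)$, and $[B]_{0,7+42j}\equiv(-1)^j\,9N_3\not\equiv 0\pmod 7$ for all $j\ge 0$.
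\end{proof}

\begin{remark}
Applying the derivations $\p_t^{49}$ and $\p_t^7$ to $D=B^2-AC$, we also get $N_{d+14}\equiv-N_d\pmod 7$ for $d\ge 3$. The regular behaviour of $N_d$ modulo $7$ was observed experimentally in~\cite{GM08}.
\end{remark}

\section{Non-vanishing of Welschinger invariants}

We now combine the results of Sections~\ref{section:Lame} and~\ref{section:interpolation} to show that the interpolating functions are non-zero, and then we count the vanishing invariants. In this section $y$ always denotes the enumerative solution.

\subsection{Non-vanishing of the interpolating functions}

\begin{theorem}\label{theorem:nonzero}
Let $0\le m_0<M$ and $s_0\ge 1$ satisfy $m_0+2s_0\equiv 1\pmod 3$. Then $[\lambda^\ord]_{m_0+Mk,\,s_0}\ne 0$ for some $k\ge 0$.
\end{theorem}
\begin{proof}
Let $\psi$ be a character of $\Gamma$, with values in the $7$-th roots of unity, and extend it to a character of $\FF_Q^2$. The map
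$$
h=\sum_\chi h_\chi\longmapsto h^\psi:=\sum_\chi\psi(\chi)h_\chi
$$
is an automorphism of the ring $\bigoplus_\chi\cH_\chi$. It commutes with $\p_x$ and $\p_t$, fixes $x$ and $t$, and is congruent to the identity modulo $\pi$. Hence $y^\psi$ is again a solution, and it does not depend on the extension of $\psi$. Its polynomial $\Delta$ is congruent to $u^3-27$ modulo $\pi$, so it has simple roots.

Fix an embedding of $\cO$ into $\CC$. Equation~\eqref{eq:third order} is linear, so for every $\zeta\in\CC$ with $\zeta^M=1$ the function
$$
\ell_{\psi,\zeta}(x):=\lambda^\psi(\zeta x,0)
$$
is a Lam\'e germ, whose constants are the constant terms of $A^\psi,B^\psi,C^\psi$. The field $\cF_{\ell_{\psi,\zeta}}$ contains the function $(\p_t^{s_0}\lambda^\psi)(\zeta x,0)$. Put $\ell:=\ell_{1,1}$.

\begin{lemma}\label{lemma:only trivial}
If $\ell_{\psi,\zeta}$ and $\ell$ are algebraically dependent over $\CC$, then $\psi=1$ and $\zeta^3=1$.
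\end{lemma}
\begin{proof}
Let $\widetilde A,\widetilde B,\widetilde C$ be the constants of $\ell_{\psi,\zeta}$. By Lemma~\ref{lemma:dependent}, we have $\ell_{\psi,\zeta}+3\widetilde A=\kappa\ell$ and
$$
u^3-3\widetilde Au^2-18\widetilde Bu-27\widetilde C=(u+3\widetilde A)^3-27\kappa^3.
$$
Hence $\widetilde A=\widetilde B=0$ and
\begin{gather}\label{eq:proportional}
\lambda^\psi(\zeta x,0)=\kappa\lambda(x,0).
\end{gather}
In particular, $\lambda^\psi(x,0)$ has no constant term and no quadratic term, and the same is true for its inverse function. By~\eqref{eq:xi}, the constant terms of $\xi_1^\psi$ and $\xi_2^\psi$ vanish. So Lemma~\ref{lemma:symmetric} applies to both $y$ and $y^\psi$.

Take the cube root of unity $\omega$ in $\ZZ_7$, and let $\rho$ be the substitution $(x,t)\mapsto(\omega x,\omega^2t)$. It maps $\cH_\chi$ to $\cH_{\rho\chi}$, where $\rho(\alpha,\beta):=(\omega\alpha,\omega^2\beta)$. The equations $\rho y_i=\omega^{n_i}y_i$ and $\rho y_i^\psi=\omega^{n_i}y_i^\psi$ become
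$$
\rho\big((y_i)_\chi\big)=\omega^{n_i}(y_i)_{\rho\chi},\qquad\psi(\chi)\,\rho\big((y_i)_\chi\big)=\omega^{n_i}\psi(\rho\chi)(y_i)_{\rho\chi}.
$$
Therefore, if $(y_i)_\chi\ne 0$, then $(y_i)_{\rho\chi}\ne 0$ and $\psi(\rho\chi)=\psi(\chi)$. For such $\chi$ we get
$$
\psi(\chi)^3=\psi(\chi+\rho\chi+\rho^2\chi)=\psi(0)=1.
$$
Since $\psi(\chi)$ is a $7$-th root of unity, $\psi(\chi)=1$. These $\chi$ generate $\Gamma$, so $\psi=1$. Finally, the coefficients of $x$ and $x^4$ in $\lambda(x,0)$ are non-zero, and~\eqref{eq:proportional} gives $\zeta^3=1$.
\end{proof}

By the orthogonality of characters,
$$
\lambda^\ord=\sum_\psi\gamma_\psi\lambda^\psi,\qquad\gamma_\psi:=\frac{1}{|\Gamma|}\sum_{\chi=(\alpha,\beta)\in\Gamma,\ \alpha\beta\ne 0}\psi(\chi)^{-1},
$$
and $\gamma_1\ne 0$ by Lemma~\ref{lemma:ordinary}. Suppose that $[\lambda^\ord]_{m,s_0}=0$ for all $m\equiv m_0\pmod M$. This means that
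\begin{gather}\label{eq:relation}
\sum_\psi\sum_{\zeta^M=1}\gamma_\psi\zeta^{-m_0}(\p_t^{s_0}\lambda^\psi)(\zeta x,0)=0.
\end{gather}
By~\eqref{eq:enumerative}, all exponents of $x$ in $g_{s_0}=(\p_t^{s_0}\lambda)(x,0)$ are congruent to $m_0$ modulo $3$. So the three terms of~\eqref{eq:relation} with $\psi=1$ and $\zeta^3=1$ add up to $3\gamma_1g_{s_0}$. By Lemma~\ref{lemma:only trivial}, each of the other terms lies in the field of a Lam\'e germ that is algebraically independent of $\ell$. Corollary~\ref{corollary:disjoint} now implies that $g_{s_0}\in\cF_\ell$ is algebraic over $\CC(x)$. This contradicts Lemma~\ref{lemma:transcendental}, and the theorem is proved.
\end{proof}

\subsection{The number of vanishing invariants}

We need a version of the Weierstrass preparation theorem with a parameter. For the basic properties of Tate algebras we refer to~\cite{BGR84}.

\begin{lemma}\label{lemma:Weierstrass}
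Let $f\in\cO\langle i,l\rangle$ be non-zero. There are a constant $c$ and a monic polynomial $R\in\cO[i]$ with the following property. For every $i\in\ZZ_7$ with $R(i)\ne 0$ there are at most $c$ numbers $\tau_j\in\overline{\QQ}_7$, with $v(\tau_j)\ge 0$, such that
$$
v(f(i,l))\le c+v(R(i))+\sum_jv(l-\tau_j)\quad\text{for all }l\in\ZZ_7.
$$
\end{lemma}
\begin{proof}
Let $K$ be the fraction field of $\cO$, and write $f=\sum_nf_n(i)l^n$. The ideal of the Tate algebra $K\langle i\rangle$ generated by the series $f_n$ is generated by a monic polynomial $R\in\cO[i]$. The quotients $h_n:=f_n/R$ tend to zero in the Gauss norm, and finitely many of them generate the unit ideal. Hence there is a constant $c_0$ with $\min_nv(h_n(i))\le c_0$ for all $i\in\ZZ_7$, and there is an index $n_0$ such that $v(h_n(i))>c_0$ for all $n>n_0$ and $i\in\ZZ_7$. By the preparation theorem, $\sum_nh_n(i)l^n$ is the product of a constant of valuation at most $c_0$, a unit of $\cO\langle l\rangle$ and a monic polynomial in $\cO[l]$ of degree at most $n_0$.
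\end{proof}

Recall that $z(d)$ is the number of indices $0\le s\le\frac{3d-1}{2}$ such that $W_{d,s}=0$.

\begin{theorem}\label{theorem:main}~\\
1. As $X\to\infty$, we have $\sum_{d\le X}z(d)=O(X\log^*X)$.\\
2. For every $\varepsilon>0$, the number of degrees $d\le X$ with $z(d)>d^\varepsilon$ is $O_\varepsilon(\log^*X)$.
\end{theorem}
\begin{proof}
We discard the pairs with $r=0$ or $s=0$; there are at most two of them in each degree. Put $m:=r-1$. By~\eqref{eq:enumerative}, the equation $W_{d,s}=0$ is equivalent to $[\lambda]_{m,s}=0$. The pairs $(m,s)$ fall into finitely many classes
$$
m=m_0+Mk,\qquad s=s_0+Ml,\qquad k,l\ge 0,
$$
where $0\le m_0<M$, $1\le s_0\le M$ and $m_0+2s_0\equiv 1\pmod 3$. It is enough to prove both estimates for the number $z_0(d)$ of vanishing invariants of degree $d$ in one class.

Within the class the degree is determined by $i:=k+2l$, namely $3d-2=m_0+2s_0+Mi$. In particular, $i\le d$. By Proposition~\ref{proposition:interpolation}, after a linear change of variables, there is a series $f\in\cO\langle i,l\rangle$ with $[\lambda^\ord]_{m,s}=f(i,l)$. By Theorem~\ref{theorem:nonzero}, $f\ne 0$. Let $c$ and $R$ be given by Lemma~\ref{lemma:Weierstrass}, and put $e(d):=v(R(i))\in[0,\infty]$.

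\bigskip

\noindent{\it A fixed degree}. Suppose that $e(d)<\infty$ and $W_{d,s}=0$, and let $n:=\min(m,s)$. Part~2 of Proposition~\ref{proposition:interpolation} gives
$$
\frac nQ-1\le v(f(i,l))\le c+e(d)+\sum_jv(l-\tau_j).
$$
Hence, with $c_1:=2Q(c+1)$, either $n\le c_1(1+e(d))$, or $v(l-\tau_j)\ge n/c_1$ for some $j$. The first inequality holds for $O(1+e(d))$ pairs of degree $d$.

To count the pairs satisfying the second one, fix $j$ and fix which of the numbers $m,s$ is the smaller. If two such pairs have minima $n<n'$, then $v(l-l')\ge n/c_1$, so
$$
n'-n\ge|l-l'|\ge 7^{n/c_1}.
$$
An increasing sequence in the interval $[0,3d]$ with this property has $O(1+\log^*d)$ terms. Since also $z_0(d)\le 2d$, we obtain, for all $d$ occurring in the class,
\begin{gather}\label{eq:one degree}
z_0(d)=O\big(1+\log^*d+\min(e(d),d)\big).
\end{gather}

\bigskip

\noindent{\it Summation over the degrees}. We have $e(d)=\sum_\sigma v(i-\sigma)$, where $\sigma$ runs over the roots of $R$ with multiplicities. Fix a root $\sigma$. At most one integer $0\le i\le X$ satisfies $v(i-\sigma)>\log_7X$, and it contributes $O(X)$ to the sum of~\eqref{eq:one degree} over $d\le X$. The inequality $v(i-\sigma)>a$ confines $i$ to one residue class modulo $7^a$, so the other integers contribute
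$$
O\bigg(\sum_{0\le a\le\log_7X}\Big(\frac{X}{7^a}+1\Big)\bigg)=O(X).
$$
This proves part~1.

If $d$ is large and $z_0(d)>d^\varepsilon$, then~\eqref{eq:one degree} implies that $v(i-\sigma)\ge d^{\varepsilon/2}$ for some root $\sigma$. Two degrees $d<d'$ with the same $\sigma$ satisfy $d'-d\ge i'-i\ge 7^{d^{\varepsilon/2}}$. So there are $O_\varepsilon(\log^*X)$ such degrees up to $X$. Applying this to every class, with $\varepsilon/2$ in place of $\varepsilon$, we get part~2.
\end{proof}

Since $|W_{d,s}|$ is a lower bound for the number of real curves~\cite{Wel05}, we arrive at the following answer to the real interpolation problem.

\begin{corollary}
Let $1\le d\le X$ and $0\le s\le\frac{3d-1}{2}$. For all but $O(X\log^*X)$ pairs $(d,s)$, every generic configuration of $3d-1-2s$ real points and $s$ pairs of complex conjugate points in $\CC\PP^2$ lies on an irreducible real rational curve of degree $d$.
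\end{corollary}

\begin{remark}
The argument does not exclude that the zero set of an interpolating function contains a line with infinitely many integer points $(d,s)$. For this reason it gives no bound of the form $o(X)$ in part~1 of Theorem~\ref{theorem:main}. Whether $W_{3,4}$ and $W_{4,5}$ are the only vanishing invariants remains open.
\end{remark}

\begin{thebibliography}{BCFN21}

\bibitem[Alc17]{Alc17} A. Alcolado. {\it Extended Frobenius manifolds and the open WDVV equations}. Ph.D. thesis, McGill University, 2017.

\bibitem[ABL11]{ABL11} A. Arroyo, E. Brugall\'e, L. L\'opez de Medrano. {\it Recursive formulas for Welschinger invariants of the projective plane}. International Mathematics Research Notices 2011, no.~5, 1107--1134.

\bibitem[Ax71]{Ax71} J. Ax. {\it On Schanuel's conjectures}. Annals of Mathematics 93 (1971), 252--268.

\bibitem[BB21]{BB21} A. Basalaev, A. Buryak. {\it Open Saito theory for $A$ and $D$ singularities}. International Mathematics Research Notices 2021, no.~7, 5460--5491.

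\bibitem[BBY12]{BBY12} J. P. Bell, S. N. Burris, K. Yeats. {\it On the set of zero coefficients of a function satisfying a linear differential equation}. Mathematical Proceedings of the Cambridge Philosophical Society 153 (2012), 235--247.

\bibitem[BCFN21]{BCFN21} D. Bl\'azquez-Sanz, G. Casale, J. Freitag, J. Nagloo. {\it A differential approach to Ax--Schanuel, I}. arXiv:2102.03384.

\bibitem[BGR84]{BGR84} S. Bosch, U. G\"untzer, R. Remmert. {\it Non-Archimedean analysis}. Grundlehren der mathematischen Wissenschaften, 261. Springer, Berlin, 1984.

\bibitem[Car41]{Car41} L. Carlitz. {\it The coefficients of the reciprocal of a series}. Duke Mathematical Journal 8 (1941), 689--700.

\bibitem[Che22]{Che22} X. Chen. {\it Steenrod pseudocycles, lifted cobordisms, and Solomon's relations for Welschinger invariants}. Geometric and Functional Analysis 32 (2022), 490--567.

\bibitem[CZ21]{CZ21} X. Chen, A. Zinger. {\it WDVV-type relations for Welschinger's invariants: applications}. Kyoto Journal of Mathematics 61 (2021), 339--376. arXiv:1809.08938.

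\bibitem[Dub99]{Dub99} B. Dubrovin. {\it Painlev\'e transcendents in two-dimensional topological field theory}. The Painlev\'e property, 287--412, Springer, New York, 1999.

\bibitem[GM08]{GM08} D. B. Gr\"unberg, P. Moree. {\it Sequences of enumerative geometry: congruences and asymptotics}. With an appendix by D. Zagier. Experimental Mathematics 17 (2008), 409--426.

\bibitem[HS12]{HS12} A. Horev, J. P. Solomon. {\it The open Gromov--Witten--Welschinger theory of blowups of the projective plane}. arXiv:1210.4034.

\bibitem[IKS03]{IKS03} I. Itenberg, V. Kharlamov, E. Shustin. {\it Welschinger invariant and enumeration of real rational curves}. International Mathematics Research Notices 2003, no.~49, 2639--2653.

\bibitem[IKS04]{IKS04} I. Itenberg, V. Kharlamov, E. Shustin. {\it Logarithmic equivalence of Welschinger and Gromov--Witten invariants}. Russian Mathematical Surveys 59 (2004), 1093--1116.

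\bibitem[KM94]{KM94} M. Kontsevich, Yu. Manin. {\it Gromov--Witten classes, quantum cohomology, and enumerative geometry}. Communications in Mathematical Physics 164 (1994), 525--562.

\bibitem[Mik05]{Mik05} G. Mikhalkin. {\it Enumerative tropical algebraic geometry in $\mathbb{R}^2$}. Journal of the American Mathematical Society 18 (2005), 313--377.

\bibitem[Mil19]{Mil19} T. Milanov. {\it The period map for quantum cohomology of $\mathbb{P}^2$}. Advances in Mathematics 351 (2019), 804--869.

\bibitem[Nis26]{Nis26} Y. Nishibuchi. {\it A unified framework for $p$-adic congruences and $p$-adic interpolations of sequences}. arXiv:2610.11648.

\bibitem[PS03]{PS03} M. van der Put, M. F. Singer. {\it Galois theory of linear differential equations}. Grundlehren der mathematischen Wissenschaften, 328. Springer, Berlin, 2003.

\bibitem[Shu06]{Shu06} E. Shustin. {\it A tropical calculation of the Welschinger invariants of real toric Del Pezzo surfaces}. Journal of Algebraic Geometry 15 (2006), 285--322.

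\bibitem[Sol07]{Sol07} J. P. Solomon. {\it A differential equation for the open Gromov--Witten potential}. Preprint, 2007.

\bibitem[Wel05]{Wel05} J.-Y. Welschinger. {\it Invariants of real symplectic 4-manifolds and lower bounds in real enumerative geometry}. Inventiones Mathematicae 162 (2005), 195--234.

\bibitem[Wel07]{Wel07} J.-Y. Welschinger. {\it Optimalit\'e, congruences et calculs d'invariants des vari\'et\'es symplectiques r\'eelles de dimension quatre}. arXiv:0707.4317.

\bibitem[Wel10]{Wel10} J.-Y. Welschinger. {\it Invariants entiers en g\'eom\'etrie \'enum\'erative r\'eelle}. arXiv:1003.2707.

\end{thebibliography}

\end{document}
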